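\documentclass{article}
\usepackage{hyperref}
\usepackage{natbib}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{multirow}
\usepackage[a4paper, top=2.5cm, bottom=3cm, left=2.5cm, right=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hur}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\covol}{covol}

\title{New Sphere Packings in Dimensions 29 and 34 to 37}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give sphere packings in dimensions $29$, $34$, $35$, $36$, and $37$ that are denser than the best ones previously known. The largest gain is in dimension $36$, where a lattice built from the hexacode and the Hurwitz quaternions raises the record center density from $4.439\ldots$ to $8$. Cutting and stacking this lattice gives the records in dimensions $34$, $35$, and $37$. The packing in dimension $29$ is a stack of copies of Vardy's $28$-dimensional packing. All proofs can be checked by hand.
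\end{abstract}

\section{Introduction}

How much of $\R^n$ can be covered by equal balls with disjoint interiors? It is customary to divide the covered fraction by the volume of the unit ball and to call the quotient the center density. If the balls have radius $\rho$ and their centers form $s$ translates of a lattice $L$, the center density is
\[
\delta=\frac{s\,\rho^{n}}{\covol(L)},
\]
where $\covol(L)$ is the volume of a fundamental cell. We write $\delta_n$ for the supremum of the center densities of all packings in $\R^n$. Throughout, the norm of a vector is its squared length.

Beyond the plane, $\delta_n$ has been determined only for $n=3$ \citep{hales2005}, $n=8$ \citep{viazovska2017}, and $n=24$ \citep{cohn2017}. In the other dimensions up to $48$ the best lower bounds come from explicit constructions, which are collected in the tables of \citet{nebetable} and \citet{cohntable}.

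Recent progress has come from cross-sections of the Leech lattice and of $P_{48p}$. \citet{chen2025} used the antipode construction of \citet{conway1996} to set records in dimensions $19$, $20$, $21$, $23$, $44$, $45$, and $47$, and they suggested that further improvements should exist below dimension $44$. \citet{dorofeev2026} then improved every dimension from $38$ to $43$. Their chain of cross-sections stops there: they prove that its next member would have center density at most $5.19\ldots$ in dimension $37$, which is below the existing record $2^{5/2}$. The records in dimensions $25$ to $37$ all go back to the last century. They include the packings of \citet{vardy1999} in dimensions $27$ to $30$ and the lattice of \citet{kschischang1992} in dimension $36$. The lattice records in this range were still current in October 2026 \citep[Table~1]{zubrilina2026}.

This note improves five of these records. We prove that
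\[
\delta_{29}\ge 1,\qquad \delta_{34}\ge \frac{4}{\sqrt3},\qquad \delta_{35}\ge 4,\qquad \delta_{36}\ge 8,\qquad \delta_{37}\ge 8,
\]
and the last four bounds are attained by lattices. Table~\ref{tab:results} compares them with the earlier values. Our packings come from codes and not from the antipode construction. They leave unchanged the records of \citet{chen2025} and \citet{dorofeev2026} in the dimensions treated there.

\begin{table}[tbh]
\centering
\begin{tabular}{|c|c|c|c|c|c|}
\hline
\multirow{2}{*}{Dimension} & \multicolumn{2}{c|}{Earlier record} & \multicolumn{2}{c|}{This note} & \multirow{2}{*}{Ratio}\\
\cline{2-5}
& Construction & Center density & Construction & Center density & \\
\hline
29 & Construction $\mathrm{B}^*$ & 0.70711 & Stacking & 1 & 1.41\\
\hline
34 & Lattice $Q_{34}$ & 2.22203 & Section of $L_{36}$ & 2.30940 & 1.04\\
\hline
35 & Lattice $B_{35}$ & 2.82843 & Section of $L_{36}$ & 4 & 1.41\\
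\hline
36 & Lattice $KP_{36}$ & 4.43943 & Lattice $L_{36}$ & 8 & 1.80\\
\hline
37 & Lattice $D_{37}$ & 5.65685 & Stacking $L_{36}$ & 8 & 1.41\\
\hline
\end{tabular}
\caption{Old and new center densities. The earlier lattices are named as in \citet{nebetable}.}
\label{tab:results}
\end{table}

\section{The Constructions}

Our main tool is a multilevel construction over the Hurwitz quaternions. Constructions of this kind go back to \citet{leech1971} and \citet{bos1982}; see also \citet{forney1988} and \citet{kschischang1992}. To reach minimal norm $8$, the standard argument needs a bottom-level code of minimum distance $8$. We use a larger code, of minimum distance $6$, and repair its words of weight $6$ in two ways. The first is a congruence modulo $4$. This is the device that underlies the Leech lattice \citep{leech1967}, here in its quaternionic form \citep{tits1980,wilson1982}. The second lets the bottom-level word select a coset of the code at the next level, in the spirit of Construction X for codes \citep{sloane1972}. The new point is that the two repairs can be made together, on overlapping sets of coordinates.

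Let $\Hur\subset\R^4$ be the ring of Hurwitz quaternions, with norm $N(x)=|x|^2$. As a lattice it has covolume $1/2$. Its elements of even norm have integer coordinates and form a two-sided ideal $P$ of index $4$. Put
\[
\omega=\tfrac12(-1+i+j+k),\qquad \pi=i-j,\qquad R=\Z[\omega]/4\Z[\omega],\qquad \F_4=\Z[\omega]/2\Z[\omega].
\]
The planes spanned by $\Z[\omega]$ and $\Z[\omega]\pi$ are orthogonal, so $N(\xi+\eta\pi)=N(\xi)+2N(\eta)$ for $\xi,\eta\in\Z[\omega]$. The sublattice $\Z[\omega]+\Z[\omega]\pi$ has covolume $3/2$, hence index $3$ in $\Hur$. It therefore maps onto the group $\Hur/2P$, which has order $64$. The kernel contains $4\Z[\omega]+2\Z[\omega]\pi$, and equals it by comparison of indices. This gives an isomorphism of additive groups
\[
\Hur/2P\;\cong\;R\times\F_4,\qquad \xi+\eta\pi\mapsto(\xi\bmod 4,\ \eta\bmod 2).
\]
For $x\in\Hur$ we write $(X,y)$ for its image, and $c\in\F_4$ for $X$ modulo $2$. Multiplication by $2$ identifies $\F_4$ with $2R$.

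If $p\in P$, then $x\bar p\in P$ has integer real part. Thus $N(x+2p)=N(x)+4\operatorname{Re}(x\bar p)+4N(p)\equiv N(x)\pmod 4$, and so
\begin{equation}\label{eq:norm}
N(x)\equiv N(X)+2\wt(y)\pmod 4,
\end{equation}
where $\wt$ is the Hamming weight. In particular, a nonzero $x\in\Hur$ satisfies
\begin{equation}\label{eq:levels}
N(x)\ge
\begin{cases}
1 & \text{in all cases},\\
2 & \text{if } c=0,\\
4 & \text{if } c=y=0,\\
8 & \text{if } X=y=0, \text{ that is, if } x\in 2P.
\end{cases}
\end{equation}

For $x\in\Hur^m$ we use the letters $X$, $y$, $c$ coordinatewise, and we set
\[
W(c,y)=\wt(c)+2\,\#\{\nu: c_\nu=0,\ y_\nu\ne0\}.
\]
By \eqref{eq:levels}, $|x|^2\ge W(c,y)$. Let $D$ be an additive subgroup of $\F_4^m\times\F_4^m$ such that $\sum_\nu c_\nu=0$ for all $(c,y)\in D$, and let $\ell:D\to\F_4$ be an additive map. These data define a lattice
\[
L(D,\ell)=\Big\{x\in\Hur^m:\ (c,y)\in D,\quad \sum_{\nu=1}^m X_\nu=2\,\ell(c,y)\Big\}.
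\]
Below, $\Tr$ denotes the trace from $\F_4$ to $\F_2$, so that $\Tr0=\Tr1=0$ and $\Tr\omega=\Tr\bar\omega=1$.

\begin{theorem}\label{th:hurwitz}
Suppose that every nonzero $(c,y)\in D$ satisfies one of the following conditions.
\begin{enumerate}
\item[(i)] $W(c,y)\ge8$.
\item[(ii)] There are a set $S$ of six coordinates and a nonzero $\lambda\in\F_4$ such that $c_\nu=\lambda$ on $S$, both $c$ and $y$ vanish outside $S$, and $\Tr(\bar\lambda\,\ell(c,y))+\wt(y)$ is odd.
\end{enumerate}
Then $L=L(D,\ell)$ has minimal norm $8$ and center density
\[
\delta(L)=|D|\cdot2^{-m-2}.
\]
If $m\ge 2$, if $L$ projects onto the last factor $\Hur$, and if $T\subset\Hur$ is a sublattice of rank $r$, then $L\cap(\Hur^{m-1}\times T)$ is a lattice of dimension $4(m-1)+r$ with center density
\[
\delta(L)\cdot\frac{2^{r/2-3}}{\covol(T)}.
\]
\end{theorem}

\begin{proof}
Let $x\in L$ be nonzero. Suppose first that $(c,y)=0$. Then $\sum X_\nu=0$, so either all $X_\nu$ vanish or at least two do not. In both cases \eqref{eq:levels} gives $|x|^2\ge8$. If (i) holds, then $|x|^2\ge W(c,y)\ge8$.

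Suppose that (ii) holds. The coordinates in $S$ contribute at least $6$ to the norm, and a nonzero coordinate outside $S$ would contribute at least $2$ more. So we may assume that $x$ is supported on $S$. Lift $\lambda$ to a power $\tilde\lambda$ of $\omega$ in $R$, and write $X_\nu=\tilde\lambda(1+2\zeta_\nu)$ with $\zeta_\nu\in\F_4$ for $\nu\in S$. Then $N(X_\nu)\equiv1+2\Tr\zeta_\nu\pmod4$, and
\[
2\,\ell(c,y)=\sum_{\nu\in S}X_\nu=2\lambda\Big(1+\sum_{\nu\in S}\zeta_\nu\Big).
\]
Hence $\Tr\sum\zeta_\nu=\Tr(\bar\lambda\,\ell(c,y))$, and \eqref{eq:norm} gives
\[
|x|^2\equiv6+2\Tr(\bar\lambda\,\ell(c,y))+2\wt(y)\equiv0\pmod4.
\]
Since $|x|^2\ge6$, it follows that $|x|^2\ge8$. The vector $(2\pi,0,\dots,0)\in L$ has norm exactly $8$, so the spheres have radius $\sqrt2$.

Each $(c,y)\in D$ has $4^m$ lifts $(X,y)$. Since $\sum c_\nu=0$, exactly $4^{m-1}$ of them have the required sum. Thus $L$ has index $4^{3m}/(4^{m-1}|D|)$ in $\Hur^m$ and covolume $2^{3m+2}/|D|$. Dividing $(\sqrt2)^{4m}$ by this covolume gives $\delta(L)$.

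If $L$ projects onto the last factor, then $\Hur^{m-1}\times\{0\}$ maps onto $\Hur^m/L$. So $L\cap(\Hur^{m-1}\times T)$ has the same index in $\Hur^{m-1}\times T$ as $L$ has in $\Hur^m$. Passing to the section therefore multiplies the covolume by $2\covol(T)$. It also removes $4-r$ factors of the radius $\sqrt2$, and the last formula follows.
\end{proof}

Our second tool is the classical stacking of layers \citep{leech1967,conway1999}. We need only the following case.

\begin{theorem}\label{th:stack}
Let $\mathcal C\subset\R^n$ be a periodic set whose points have mutual squared distances at least $4\rho^2$, and let $\delta$ be the center density of the packing of radius $\rho$ with these centers. Suppose that $t\in\R^n$ satisfies $|x+t-x'|^2\ge3\rho^2$ for all $x,x'\in\mathcal C$. Then
\[
(\mathcal C\times2\rho\Z)\ \cup\ \big((\mathcal C+t)\times(\rho+2\rho\Z)\big)
\]
is the set of centers of a packing of radius $\rho$ in $\R^{n+1}$ with the same center density $\delta$. It is a lattice if $\mathcal C$ is a lattice containing $2t$.
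\end{theorem}

\begin{proof}
Points in adjacent layers have squared distance at least $3\rho^2+\rho^2$, and all other pairs of distinct layers are at least $2\rho$ apart. The layers have spacing $\rho$, which cancels the extra factor $\rho$ in the center density. If $\mathcal C$ is a lattice containing $2t$, the set is the lattice generated by $\mathcal C\times\{0\}$ and $(t,\rho)$.
\end{proof}

\section{Results}

For dimensions $34$ to $37$ we apply Theorem~\ref{th:hurwitz} with $m=9$. We split the nine coordinates into three blocks of three and write $y=(a\,|\,b\,|\,d)$ with $a,b,d\in\F_4^3$. Let $\mathcal X\subset\F_4^6$ be the hexacode \citep[Chapter~3]{conway1999}. We use only that it is a linear code with $4^3$ words and minimum distance $4$.

\paragraph{Dimension $36$.} Let $D$ consist of all pairs $(c,y)$ such that, for some $\lambda,\mu\in\F_4$,
\begin{gather*}
c=(\lambda,\ \lambda,\ \lambda\ \mid\ \mu,\ \mu\omega,\ \mu\bar\omega\ \mid\ \lambda+\mu,\ \lambda+\mu\omega,\ \lambda+\mu\bar\omega),\\
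a_1+a_2+a_3=\mu,\qquad (b\,|\,a+d)\in\mathcal X,
\end{gather*}
and put $\ell(c,y)=\omega\lambda$. Then $D$ is an additive group, $\ell$ is additive, and the coordinates of $c$ sum to zero. There are $4^2$ choices of $(\lambda,\mu)$. For each of them there are $4^2$ choices of $a$ and $4^3$ choices of the word of $\mathcal X$, and these determine $b$ and $d$. So $|D|=2^{14}$. We check the hypothesis of Theorem~\ref{th:hurwitz} for a nonzero $(c,y)\in D$ in four cases.

\begin{itemize}
\item $\lambda\ne0$ and $\mu\ne0$. Exactly one coordinate of $c$ vanishes, so $W\ge8$.

\item $\lambda=0$ and $\mu\ne0$. The word $c$ has weight $6$ and vanishes on the first block. Since $a_1+a_2+a_3=\mu$, we have $a\ne0$. So $W\ge6+2$.

\item $\lambda\ne0$ and $\mu=0$. The word $c$ equals $\lambda$ on the first and third blocks and vanishes on the second. If $b\ne0$, then $W\ge6+2$. If $b=0$, then $(0\,|\,a+d)$ is a word of $\mathcal X$ of weight at most $3$, so $a=d$ and $\wt(y)$ is even. Also $\Tr(\bar\lambda\,\ell(c,y))=\Tr\omega=1$. Thus (ii) holds.

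\item $\lambda=\mu=0$. Here $W=2\wt(y)$. If $(b\,|\,a+d)\ne0$, then $\wt(y)\ge\wt(b\,|\,a+d)\ge4$. Otherwise $y=(a\,|\,0\,|\,a)$, where $a$ is nonzero and has coordinate sum zero, and again $\wt(y)\ge4$. So $W\ge8$.
\end{itemize}

Therefore $L_{36}=L(D,\ell)$ is a $36$-dimensional lattice with minimal norm $8$ and center density
\[
\delta=2^{14}\cdot2^{-11}=8.
\]

\paragraph{Dimension $35$.} The lattice $L_{36}$ projects onto its last factor. Indeed, to realize a given residue $(X_9,y_9)$, take $\lambda=c_9$, $\mu=0$, $a=d=(0,y_9,y_9)$, and $b=0$, and adjust $X_1$ by an element of $2R$ to obtain the required sum. This suffices because $L_{36}$ contains $(2P)^9$.

Take $T=\Z+\Z\omega+\Z i$, whose Gram matrix is
\[
\frac12\begin{bmatrix}2&-1&0\\-1&2&1\\0&1&2\end{bmatrix}.
\]
The determinant is $1/2$, so Theorem~\ref{th:hurwitz} gives a $35$-dimensional lattice with center density
\[
\delta=8\cdot2^{-3/2}\cdot\sqrt2=4.
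\]

\paragraph{Dimension $34$.} Take $T=\Z[\omega]$, which has covolume $\sqrt3/2$. The resulting $34$-dimensional lattice has center density
\[
\delta=8\cdot2^{-2}\cdot\frac{2}{\sqrt3}=\frac4{\sqrt3}=2.30940\ldots\,.
\]

\paragraph{Dimension $37$.} Let $t=(\pi,0,0\,|\,\pi,0,0\,|\,\pi,0,0)$, so that $2t\in(2P)^9\subset L_{36}$. We claim that $|x+t|^2\ge6$ for every $x\in L_{36}$. Adding $t$ does not change $c$, and it replaces $y$ by $y'=(a+e\,|\,b+e\,|\,d+e)$, where $e=(1,0,0)$. If $c\ne0$, then $\wt(c)\ge6$ and the claim holds. If $c=0$, it is enough to show that $\wt(y')\ge3$.

Put $h=(b\,|\,a+d)\in\mathcal X$. If $h\ne0$, then
\[
\wt(y')\ge\wt(b+e\,|\,a+d)\ge\wt(h)-1\ge3.
\]
If $h=0$, then $y'=(a+e\,|\,e\,|\,a+e)$. The coordinates of $a+e$ sum to $1$, so all three blocks are nonzero. This proves the claim. Theorem~\ref{th:stack} with $\rho=\sqrt2$ now gives a $37$-dimensional lattice with center density
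\[
\delta=8.
\]

For dimension $29$ we stack the packings of Construction $\mathrm B^*$ \citep{vardy1995,vardy1999}. The next theorem is the case of Theorem~\ref{th:stack} that we need. The first half of its proof is Vardy's argument, repeated for completeness.

\begin{theorem}\label{th:bstar}
Let $n\ge24$, and let $C,C'\subset\F_2^n$ be mutually orthogonal linear codes of dimension $k$, with even weights and minimum distance at least $8$. Suppose that there is a word $f\in\F_2^n$ such that all words of $f+C$ and of $f+C'$ have weight at least $6$. Then there is an $(n+1)$-dimensional packing with center density $2^{k-n/2}$.
\end{theorem}

\begin{proof}
View binary words as vectors with entries $0$ and $1$, write $\one$ for the all-ones vector, and set
\[
E=\Big\{2p+4z:\ p\in C,\ z\in\Z^n,\ \textstyle\sum z_\nu\text{ even}\Big\},\qquad
O=\Big\{\one+2p'+4z':\ p'\in C',\ z'\in\Z^n,\ \textstyle\sum z'_\nu\text{ odd}\Big\}.
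\]
The difference of two distinct points of $E$ either has at least eight coordinates congruent to $2$ modulo $4$, or is $4z$ for a nonzero $z$ with even sum. Its norm is thus at least $32$. The same holds in $O$.

The difference $\one+2(p'-p)+4(z'-z)$ between a point of $O$ and a point of $E$ has odd coordinates. If all of them were $\pm1$, then $z'_\nu-z_\nu$ would be $-1$ where $(p_\nu,p'_\nu)=(0,1)$, and $0$ elsewhere. The number of such positions is even, since $p'$ has even weight and is orthogonal to $p$. This contradicts the parity of $\sum(z'_\nu-z_\nu)$. So the difference has norm at least $n+8\ge32$.

Thus $\mathcal C=E\cup O$ carries spheres of radius $\rho=\sqrt8$. It consists of $2^{k+1}$ translates of a lattice of covolume $2\cdot4^n$, so its center density is $2^{k-n/2}$.

Now take $t=2f$ and $x,x'\in\mathcal C$. If $x$ and $x'$ both lie in $E$, or both lie in $O$, then $x+t-x'$ has at least six coordinates congruent to $2$ modulo $4$. Otherwise all its $n$ coordinates are odd. In either case its norm is at least $24=3\rho^2$, and Theorem~\ref{th:stack} applies.
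\end{proof}

\paragraph{Dimension $29$.} We use the $[28,14,8]$ double circulant code of \citet{karlin1969}. What has to be shown is that it has a coset of minimum weight at least $6$. The argument depends on the symmetries of the code, so we first derive the properties that we need.

Let $\Omega=\F_{13}\cup\{\infty\}$. Let $A$ be the symmetric binary matrix indexed by $\Omega$ with $A_{\alpha\beta}=1$ exactly when $\alpha,\beta\in\F_{13}$ and $\alpha-\beta$ is a nonzero square. All its rows have even weight. Write $u\equiv v$ if $u-v\in\{0,\one\}$, and put
\[
C=\{(u\,|\,v):\ u,v\in\F_2^\Omega,\ \wt(u)\text{ even},\ v\equiv Au\},\qquad C'=\{(v\,|\,u):\ (u\,|\,v)\in C\}.
\]
Both codes have dimension $14$ and contain the all-ones word, and both halves of every codeword have even weight. The codes are orthogonal because $u\cdot Au'+Au\cdot u'=0$.

The group $G=\mathrm{PSL}_2(13)$ acts $2$-transitively on $\Omega$ and is generated by $\alpha\mapsto\alpha+1$ and $\alpha\mapsto-1/\alpha$. The first map preserves $A$. The second replaces $A_{\alpha\beta}$ by $A_{\alpha\beta}+s_\alpha+s_\beta$, where $s_\alpha=0$ if $\alpha$ is a nonzero square and $s_\alpha=1$ otherwise. For $u$ of even weight this changes $Au$ only by a multiple of $\one$. Hence $G$, acting on both halves at once, preserves $C$ and $C'$.

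Let $u_0$, $q$, and $q'$ be the indicator vectors of $\{0,\infty\}$, of the six nonzero squares, and of the six nonsquares. Then $Au_0=q$. A nonzero element of $\F_{13}$ is a sum of two nonzero squares in two ordered ways if it is a square, and in three if it is not, while $0$ is such a sum in six ways. So $Aq=q'$, and $(A^2+A+I)u_0=\one$. The images of $u_0$ under $G$ span the words of even weight. It follows that every $(u\,|\,v)\in C$ satisfies $u\equiv(A+I)v$ as well as $v\equiv Au$.

If one half of a nonzero codeword vanishes, the other half is therefore $\one$. If one half has weight $2$, we may take it to be $u_0$. The other half is then $q$, $q+u_0$, or a complement of one of these, and has weight $6$ or $8$. In all remaining cases both halves have weight at least $4$. So $C$ and $C'$ have minimum distance $8$.

Now choose $\sigma\in G$ of order $7$. A point stabilizer in $G$ has order $78$, so $\sigma$ has two orbits of size $7$ on $\Omega$. Let $w$ be the indicator vector of one of them, and put $f=(w\,|\,w)$. The coset $f+C$ is invariant under $\sigma$ and consists of words of even weight. It is not $C$, since $w$ has odd weight.

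Suppose that $f+C$ contains a word $g$ of weight at most $4$. A word fixed by $\sigma$ has weight divisible by $7$, so $g,\sigma g,\dots,\sigma^6g$ are distinct. The sum of any two of them is a nonzero word of $C$, and so has weight at least $8$. Hence these seven words have weight $4$ and disjoint supports, and their sum is the all-ones word, which lies in $C$. But a sum of seven words of $f+C$ lies in $f+C$. This contradiction shows that all words of $f+C$ have weight at least $6$. Exchanging the two halves gives the same for $f+C'$.

Theorem~\ref{th:bstar} with $n=28$ and $k=14$ now yields a $29$-dimensional packing with center density
\[
\delta=2^{14-14}=1.
\]

\paragraph{Remark.} The estimate proved for $t$ in dimension $37$ holds equally for $\omega t$ and $\bar\omega t$. So the vectors $(x+\xi t,\sqrt2\,\xi)$ with $x\in L_{36}$ and $\xi\in\Z[\omega]$ form a $38$-dimensional lattice with minimal norm $8$ and center density $16/\sqrt3=9.23\ldots$\,. This falls just short of the record $9.48\ldots$ of \citet{dorofeev2026}. We do not know whether another choice of $D$ and $\ell$, with deeper holes, would close the gap.

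\end{document}
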